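\documentclass[11pt]{amsart}

\usepackage[dvipsnames]{xcolor}
\usepackage{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[citecolor=PineGreen,colorlinks=true,linkcolor=RoyalBlue,urlcolor=BrickRed]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\osc}{osc}
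\DeclareMathOperator{\err}{err}

\title[Activated random walk explodes at criticality]{Activated random walk explodes at the critical density in dimensions one, two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dickman, Rolla and Sidoravicius predicted that activated random walk on $\Z^d$ does not fixate at its critical density. We prove this for $d\leq 3$, for every sleep rate, and for every i.i.d.\ initial configuration with a finite moment of order greater than $2d$. We also show that the critical odometer in a box of radius $r$ exceeds every multiple of $r^{(4-d)/2}$ infinitely often, and that the subcritical odometer diverges as the density increases to its critical value. These are analogues of the critical explosion theorems for the divisible sandpile, whose proofs use that the critical density is known explicitly. We replace that input by a dichotomy. Either activated random walk follows the divisible sandpile closely enough to inherit its explosion, or its own fluctuations are larger. In the second case a regularity estimate shows that, if the system fixates, it also fixates at a strictly higher density.
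\end{abstract}
\maketitle

{\small\tableofcontents}

\section{Introduction}

In the divisible sandpile, a site with mass above $1$ shares its excess equally among its neighbors. \citet{LMPU} proved that on a vertex-transitive graph, i.i.d.\ masses of mean exactly $1$ and positive finite variance explode: every site emits infinite mass. \citet{BPS} extended this to all infinite graphs of bounded degree. The divisible sandpile is the simplest of a family of conservative models with an absorbing-state phase transition. For the particle models in this family the critical density is in general not explicit, and the behavior at that density is much less understood. In this paper we prove critical explosion for one of the most studied of them.

In \textbf{activated random walk} on $\Z^d$ with sleep rate $\lambda\in(0,\infty)$, each particle is active or asleep. Active particles perform independent continuous-time simple random walks with jump rate $1$. An active particle that is alone at its site falls asleep at rate $\lambda$, and it stays in place until another particle arrives and wakes it. Initially there are $\sigma(x)$ particles at $x$, all active. The system \textbf{fixates} if the state of each site is eventually constant, and otherwise it \textbf{explodes}. \citet{RSZ} showed that there is a critical density $\rho_c=\rho_c(d,\lambda)$ such that every ergodic initial configuration fixates if its density is below $\rho_c$ and explodes if its density is above $\rho_c$. It is known that $0<\rho_c<1$; see \citet{RS12}, \citet{ST18}, \citet{AFG} and the references there.

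\citet{DRS} predicted that the system does not fixate at $\rho_c$; see also \citet[Section~1.4]{Rolla}. We prove this conjecture in dimensions at most three. To our knowledge it was open in every dimension, including $d=1$, for every finite sleep rate.

\begin{theorem}[Explosion at criticality]\label{thm:main}
Let $d\in\{1,2,3\}$ and $\lambda\in(0,\infty)$. Let $(\sigma(x))_{x\in\Z^d}$ be i.i.d., nonconstant and $\N_0$-valued, with mean $\rho$ and with $\E[\sigma(0)^p]<\infty$ for some $p>2d$. If $\rho=\rho_c$, then activated random walk started from $\sigma$ explodes almost surely. Hence it fixates if and only if $\rho<\rho_c$.
\end{theorem}

The theorem covers Poisson, Bernoulli and geometric initial configurations. It follows from a quantitative statement. Let $Q_r\coloneqq\{-r,\dots,r\}^d$, and let the \textbf{odometer} $u_r(x)$ be the number of jumps out of $x$ when $\sigma$ is stabilized in $Q_r$, particles being removed when they leave $Q_r$. In the site-wise construction recalled in Section~\ref{sec:super}, $u_r(x)$ increases to a limit $u_\infty(x)$, and explosion corresponds to $u_\infty(0)=\infty$.

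\begin{theorem}[Growth of the critical odometer]\label{thm:growth}
Under the hypotheses of Theorem~\ref{thm:main}, with $\rho=\rho_c$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\limsup_{r\to\infty}\P\bigl(u_r(0)>A\,r^{(4-d)/2}\bigr)>0$ for every $A<\infty$.
\item $\limsup_{r\to\infty}u_r(0)/r^{(4-d)/2}=\infty$ almost surely.
\end{enumerate}
\end{theorem}

\begin{corollary}[Divergence from below]\label{cor:below}
Let $d\in\{1,2,3\}$ and $\lambda\in(0,\infty)$, and let $\sigma$ be i.i.d.\ Poisson with mean $\rho$ under $\P_\rho$. As $\rho\uparrow\rho_c$, the odometer $u_\infty(0)$ tends to infinity in probability, and
\[
\limsup_{\rho\uparrow\rho_c}\;(\rho_c-\rho)^{(4-d)/d}\,\E_\rho[u_\infty(0)]>0\,.
\]
\end{corollary}

Theorem~\ref{thm:growth}(i) combines Propositions~\ref{prop:gaussian} and~\ref{prop:rough}. The other statements are deduced from it in Section~\ref{sec:end}. Our argument does not settle the conjecture for $d\geq4$; see Section~\ref{sec:open}.

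\subsection{Proof ideas}
For the divisible sandpile with capacity $\rho$, the odometer in $Q_r$ is at least the potential $Y_r$, which is the Green operator of $Q_r$ applied to $\sigma-\rho$. When $d\leq3$, the variable $Y_r(0)$ has Gaussian fluctuations of order $r^\alpha$, where $\alpha\coloneqq(4-d)/2$, and this forces explosion. To copy this argument one would need to know that activated random walk retains density $\rho_c$ in $Q_r$ up to an error of order $r^{-d/2}$. We do not know this, and the proof is designed to avoid it.

The odometer is the least \emph{supersolution} of a system of random inequalities (Section~\ref{sec:super}). Our basic tool says that adding a deterministic function $f$ to a supersolution is, in law and up to a small error, the same as subtracting $\Delta f$ from the initial configuration (Section~\ref{sec:transfer}). By bending local supersolutions into paraboloids and taking their minimum, we obtain a finite-size criterion (Section~\ref{sec:criterion}): if a flat configuration of density $\rho$ is likely to have odometer at most $H$ throughout $Q_L$, then $\rho_c\geq\rho-16H/L^2$.

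We then introduce a \emph{deviation scale} $N(r)$. It measures, in a weak $L^{40}$ norm, how far the odometer of a flat configuration in $Q_r$ strays from its boundary value. There are two regimes, and we need not decide which one holds at $\rho_c$.
\begin{itemize}
\item \textit{Gaussian} ($N(r)=O(r^\alpha)$ along a subsequence; Section~\ref{sec:gaussian}). The odometer is at least $Y_r-O(r^\alpha)$ with good probability, and the divisible sandpile argument applies.
\item \textit{Rough} ($N(r)/r^\alpha\to\infty$; Section~\ref{sec:rough}). Since $N$ grows polynomially, there are scales $R$ that dominate all smaller scales. At such a scale the odometer divided by $N(R)$ is equicontinuous, and a deviation of order $N(R)$ has probability bounded below. If the deviation is upward, then by equicontinuity it affects typical sites, and the odometer at the origin is large. Otherwise only downward deviations occur. Each of them holds the odometer down on a macroscopic cube. Many such cubes together allow us to raise the density slightly and still satisfy the finite-size criterion, so $\rho<\rho_c$.
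\end{itemize}

\subsection{Related work}
Non-fixation at criticality was known in two cases where $\rho_c$ is explicit: totally asymmetric walks on $\Z$, and sleep rate $\lambda=\infty$. For both, see \citet{CRS14} and the references there. For symmetric walks on $\Z$, \citet{HJJ} and \citet{Forien} proved that $\rho_c$ is the limiting density of the driven-dissipative chain, and \citet{JJM} proved regularity and heavy-tail properties of its stationary state. These results control particle numbers in an interval of length $r$ up to $o(r)$, whereas the fluctuations relevant at $\rho_c$ have order $\sqrt r$.

The Gaussian regime follows the variance-growth arguments of \citet{LMPU} and \citet{BPS}. \citet{BPdiv} determined the rate of critical explosion of the divisible sandpile, and \citet{BPpark} compared the parking process with it. The coupling in Section~\ref{sec:transfer} is a quantitative, finite-volume form of the two-stage coupling of \citet{RSZ}. Supersolutions with negative particle numbers appear in the least action principle of \citet{FLP}, and the odometer viewpoint is central to \citet{HJJ}. A union bound over deterministic boundary inputs, which we use repeatedly, appears in one dimension in \citet{JJM}.

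We also borrow from the theory of elastic interfaces in random media, which physicists have related to stochastic sandpiles \citep{LDW}. Proposition~\ref{prop:transfer} is an approximate version of the statistical tilt symmetry of those models \citep{NF}. \citet{DDS} proved pinning by gluing local supersolutions, and \citet{BT} developed finite-size criteria for interface motion. The proof of Lemma~\ref{lem:equi} adapts the scaling method of \citet{Simon}.

\subsection{Notation and setup}
Throughout, $d\in\{1,2,3\}$ and $\alpha=(4-d)/2\in[1/2,3/2]$. A \textbf{cube} of radius $r\in\N$ is a translate of $Q_r$. For finite $V\subset\Z^d$, let $\partial V$ be the set of sites outside $V$ with a neighbor in $V$, and let $\bar V\coloneqq V\cup\partial V$. We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms of a site, $\|f\|$ for the supremum norm of a function, and $\osc(f;W)\coloneqq\max_Wf-\min_Wf$. Constants $c,C$ may change from line to line. They depend only on $d$ and, from Section~\ref{sec:gaussian} on, on the law of $\sigma(0)$. Further dependence is shown by subscripts.

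The Laplacian is normalized as $\Delta f(x)\coloneqq\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$. Let $(X_n)$ be discrete-time simple random walk and $\tau_V$ its exit time from $V$. The \textbf{Green function} $G_V(x,y)$ is the expected number of visits to $y$ before $\tau_V$, starting from $x$. The function $G_Vf\coloneqq\sum_yG_V(\cdot,y)f(y)$ vanishes off $V$ and satisfies $-\Delta G_Vf=f$ on $V$. Optional stopping gives
\begin{equation}\label{eq:exit}
G_V\one(x)=\E_x[\tau_V]=\E_x|X_{\tau_V}-x|^2,\qquad G_{Q_r}\one(0)\geq r^2,\qquad \|G_{Q_r}\one\|\leq12r^2\,.
\end{equation}
We use the following standard estimates \citep[Chapters~4 and~6]{LL}. For $d=1,2,3$ respectively, $G_{Q_r}(x,y)$ is at most $Cr$, $C\log\frac{Cr}{1+|x-y|}$ and $\frac{C}{1+|x-y|}$. Hence, for every cube $B$ of radius $s\leq r$,
\begin{equation}\label{eq:green-cube}
\|G_{Q_r}\one_B\|\leq Cs^2(r/s)^{\alpha-1/4}\,.
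\end{equation}
If $J\geq4$ and $h$ is harmonic in $Q_{Js}$, then
\begin{equation}\label{eq:gradient}
\osc(h;Q_{2s})\leq CJ^{-1}\osc(h;\partial Q_{Js})\,.
\end{equation}

\section{Supersolution representation}\label{sec:super}

A field of \textbf{instructions} $\cI$ consists of independent variables $(\xi_{x,k})_{x\in\Z^d,k\geq1}$ and $(\beta_{x,k})_{x\in\Z^d,k\geq0}$. The \textbf{arrow} $\xi_{x,k}$ is a uniform neighbor of $x$, and the \textbf{threshold} $\beta_{x,k}$ is Bernoulli with mean $\lambda/(1+\lambda)$. For finite $V$ and $m\colon\bar V\to\N_0$, the net inflow at $x\in V$ is
\[
\cL m(x)\coloneqq\sum_{y\sim x}\#\{1\leq k\leq m(y):\xi_{y,k}=x\}-m(x)\,.
\]
It is monotone in the following sense:
\begin{equation}\label{eq:monotone}
\text{if $m(x)=m'(x)$ and $m(y)\leq m'(y)$ for all $y\sim x$, then }\cL m(x)\leq\cL m'(x)\,.
\end{equation}

\begin{definition}
A \textbf{supersolution} for $\eta\colon V\to\Z$ in $V$ is a function $m\colon\bar V\to\N_0$ such that
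\[
\eta(x)+\cL m(x)\leq\beta_{x,m(x)}\qquad\text{for all }x\in V\,.
\]
\end{definition}

Both $\eta$ and $\eta+\cL m$ may take negative values. A supersolution in $V$ restricts to a supersolution in every subset of $V$.

\begin{lemma}[Least action and comparison]\label{lem:least}
Let $V$ be finite, $\eta\colon V\to\Z$ and $b\geq0$. Almost surely, among the supersolutions that are at least $b$ on $\partial V$ there is a pointwise least one, $u=u_V^b(\eta)$. It equals $\lceil b\rceil$ on $\partial V$. If $W\subseteq V$ and $m$ is a supersolution in $W$ with $m\geq u$ on $\partial W$, then $m\geq u$ on $W$.
\end{lemma}

\begin{proof}
Let $w_0$ equal $0$ on $V$ and $\lceil b\rceil$ on $\partial V$. Given $w_n$, take the first $x\in V$, in a fixed order, with $\eta(x)+\cL w_n(x)>\beta_{x,w_n(x)}$, and \textbf{topple} it by setting $w_{n+1}\coloneqq w_n+\one_{\{x\}}$. Only sites with $\eta+\cL w_n\geq1$ are toppled, so
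\begin{equation}\label{eq:height-lower}
\eta+\cL w_n\geq\min(\eta,0)\quad\text{on }V\,.
\end{equation}
The sum of $\eta+\cL w_n$ over $V$ is nonincreasing, so $\eta+\cL w_n$ is also bounded above. If a site toppled infinitely often, then almost surely it would send infinitely many particles to each neighbor, and its neighbors in $V$ would topple infinitely often too. Infinitely many particles would then leave $V$, contradicting~\eqref{eq:height-lower}. So the procedure stops at a supersolution $u$.

Let $W$ and $m$ be as in the statement. Then $w_n\leq u\leq m$ on $\partial W$ for every $n$. If $w_n\leq m$ on $W$, then by~\eqref{eq:monotone} no $x\in W$ with $w_n(x)=m(x)$ can be toppled. By induction $u\leq m$ on $W$. The case $W=V$ gives minimality.
\end{proof}

In the site-wise construction of activated random walk \citep{RS12}, each site carries an i.i.d.\ list of jump and sleep instructions. Let $\xi_{x,k}$ be the target of the $k$-th jump instruction at $x$. Let $\beta_{x,k}$ indicate that a sleep instruction lies between the $k$-th and $(k+1)$-st jump instructions, or before the first one if $k=0$. These variables have the law above. Consider a site that has made $k$ jumps. If it holds at least two particles, it makes its next jump. A lone particle falls asleep if $\beta_{x,k}=1$ and jumps otherwise. Once asleep it can be woken only by a second particle, which forces the next jump. Thus the procedure in Lemma~\ref{lem:least} is a legal stabilization, and
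\[
u_r=u^0_{Q_r}(\sigma)\,.
\]
By minimality, $u_V^0(\sigma)$ is increasing in $V$. We write $u_\infty\coloneqq\lim_ru_r$. The only results about the infinite system that we need for Theorems~\ref{thm:main} and~\ref{thm:growth} are the following.

\begin{theorem}[\citealp{RS12,RSZ}]\label{thm:RSZ}
Let $\sigma\colon\Z^d\to\N_0$ be translation-ergodic with finite mean $\rho$, and independent of the instructions. The probability of fixation equals $\P(u_\infty(0)<\infty)$. It is $1$ if $\rho<\rho_c$ and $0$ if $\rho>\rho_c$.
\end{theorem}

We will compare $\sigma$ with deterministic configurations. For $\rho\in\R$, define the \textbf{flat configuration} $\eta_\rho$ by
\begin{equation}\label{eq:flat}
\eta_\rho\coloneqq\rho-\Delta\chi_\rho,\qquad \chi_\rho(x)\coloneqq\rho|x|^2-2d\Bigl\lfloor\frac{\rho|x|^2}{2d}\Bigr\rfloor\in[0,6]\,.
\end{equation}
It is integer-valued, being $2d$ times the Laplacian of an integer-valued function.

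\section{Transfer of supersolutions}\label{sec:transfer}

Write $\cL m=\Delta m+Z(m)$. We first show that the potential of the noise $Z(m)$ is small. Call $t$ \textbf{admissible} for $V$ if $V$ lies in a cube of some radius $r\geq1$ with $t\geq r^{9\alpha/10}$. An \textbf{exploration} is a sequence $w_n\colon\bar V\to\N_0$ in which $w_0$ is deterministic and each step either does nothing or increases one coordinate by $1$. The choice of step may depend on the arrows $\xi_{x,k}$ with $k\leq w_n(x)$ and on randomness independent of all the arrows. Set
\[
\err(t)\coloneqq C_0\exp(-t^{1/10})\,,
\]
where $C_0=C_0(d)$ is large enough that the next lemma holds and $\err(100)\geq1$.

\begin{lemma}[Noise bound]\label{lem:noise}
If $t$ is admissible for $V$ and $(w_n)$ is an exploration, then with probability at least $1-\err(t)/2$,
\[
\|G_VZ(w_n)\|\leq t/10\qquad\text{for every $n$ with }\|w_n\|\leq4t^{11/10}\,.
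\]
\end{lemma}

\begin{proof}
Admissibility gives $|V|\leq Ct^7$ and $\max_{x,y}G_V(x,y)\leq Ct^{3/4}$. Fix $x\in V$ and let $g\coloneqq G_V(x,\cdot)$. Then
\[
G_VZ(m)(x)=\sum_{y\in\bar V}\sum_{k=1}^{m(y)}\Bigl(g(\xi_{y,k})-\frac1{2d}\sum_{z\sim y}g(z)\Bigr)\,.
\]
Reveal the arrows used by $w_0$ one at a time, and then those used by the exploration, stopping before a coordinate would exceed $4t^{11/10}$. The partial sums form a martingale with increments at most $Ct^{3/4}$. Its predictable quadratic variation is at most
\[
4t^{11/10}\sum_y\frac1{2d}\sum_{z\sim y}\bigl(g(z)-g(y)\bigr)^2=8t^{11/10}G_V(x,x)\leq Ct^{37/20}\,.
\]
By the inequality of \citet{Freedman}, a martingale with increments at most $a$ and predictable variation at most $v$ reaches absolute value $s$ with probability at most $2\exp(-s^2/(2v+2as))$. With $s=t/10$ this is at most $2\exp(-ct^{3/20})$. Now sum over $x\in V$.
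\end{proof}

\begin{proposition}[Transfer]\label{prop:transfer}
Let $t$ be admissible for $V$. Let $\eta,\eta'\colon V\to\Z$ and $f,f'\colon\bar V\to[0,t^{11/10}]$ be deterministic, and suppose that
\begin{equation}\label{eq:transfer-hyp}
\eta'+\Delta f'\leq\eta+\Delta f+\Delta\chi\quad\text{on }V
\end{equation}
for some $\chi\colon\bar V\to\R$ with $\|\chi\|\leq t/10$. There is a coupling of two instruction fields $\cI,\cI'$ on $\bar V$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item With probability at least $1-\err(t)$, for every $\cI$-supersolution $m\geq f$ for $\eta$ there is an $\cI'$-supersolution $m'\geq f'$ for $\eta'$ with
\[
\|(m'-f')-(m-f)\|\leq t\,.
\]
\item The arrows and thresholds of $\cI'$ with indices $(x,k)$, $k<f'(x)$, are independent of $\cI$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $t\geq100$, since otherwise independent fields will do. Let $\cI$ and $\cI''$ be independent instruction fields, and mark objects built from $\cI'$ or $\cI''$ by primes. Put $\psi\coloneqq\lceil f\rceil$ and $\zeta\coloneqq\eta+\cL\psi$.

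\emph{Step 1: The coupling.} Start from $w_0\coloneqq\lceil f'\rceil$. As long as some $x\in V$ has $\eta'(x)+\cL''w_n(x)>\zeta(x)$, increase $w_n$ by one at the first such site. As in Lemma~\ref{lem:least}, this stops almost surely, at a function $w$ with $\eta'+\cL''w\leq\zeta$ on $V$. Let $\cI'$ take the arrows with $k\leq w(x)$ and the thresholds with $k<w(x)$ from $\cI''$, and set
\[
\xi'_{x,w(x)+k}\coloneqq\xi_{x,\psi(x)+k}\quad(k\geq1),\qquad \beta'_{x,w(x)+k}\coloneqq\beta_{x,\psi(x)+k}\quad(k\geq0)\,.
\]
Given $\zeta$, the event that $w$ equals a given function $v$ depends only on the arrows $\xi''_{x,k}$ with $k\leq v(x)$. The entries copied from $\cI$ are independent of $(\zeta,\cI'')$. Hence $\cI'$ has the correct law. Property~(b) holds since $w\geq f'$.

If $m\geq f$ is an $\cI$-supersolution, put $m'\coloneqq w+m-\psi\geq f'$. For $x\in V$,
\[
\eta'(x)+\cL'm'(x)=\eta'(x)+\cL''w(x)+\cL m(x)-\cL\psi(x)\leq\eta(x)+\cL m(x)\leq\beta_{x,m(x)}=\beta'_{x,m'(x)}\,.
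\]
So $m'$ is an $\cI'$-supersolution, and $-1\leq(m'-f')-(m-f)\leq w-f'$. It remains to show that $w-f'\leq t$ with probability at least $1-\err(t)$.

\emph{Step 2: The maximum principle.} Let $A_n\coloneqq\{x:w_n(x)>w_0(x)\}\subseteq V$. On $A_n$ we have $\eta'+\cL''w_n\geq\zeta$. Indeed this holds just after a site is toppled, and topplings elsewhere preserve it. Define
\[
F_n\coloneqq G_V\bigl(Z''(w_n)-Z(\psi)\bigr),\qquad D_n\coloneqq(w_n-f')-(\psi-f)+\chi-F_n\,.
\]
On $A_n$, hypothesis~\eqref{eq:transfer-hyp} gives
\[
\Delta D_n=\cL''w_n-\cL\psi-\Delta f'+\Delta f+\Delta\chi\geq\eta-\eta'-\Delta f'+\Delta f+\Delta\chi\geq0\,.
\]
On $\bar V\setminus A_n$ we have $D_n\leq1+\|\chi\|+\|F_n\|$. By the maximum principle this bound holds on all of $\bar V$, so
\begin{equation}\label{eq:park}
w_n-f'\leq2+2\|\chi\|+2\|F_n\|\,.
\end{equation}
Apply Lemma~\ref{lem:noise} to $(w_n)$ and to the constant exploration $\psi$. With probability at least $1-\err(t)$, the bound $\|w_n\|\leq4t^{11/10}$ implies $\|F_n\|\leq t/5$. By~\eqref{eq:park} it then implies $w_n-f'\leq t$, and hence $\|w_{n+1}\|\leq4t^{11/10}$. Induction gives $w-f'\leq t$.
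\end{proof}

We call an application of Proposition~\ref{prop:transfer} a \textbf{transfer} from $(\eta,f)$ to $(\eta',f')$ with tolerance $t$. By~\eqref{eq:flat}, when checking~\eqref{eq:transfer-hyp} we may replace $\eta_\rho$, or any translate of it, by the constant $\rho$, and absorb the bounded correction into $\chi$. In particular, a transfer can move a supersolution for $\eta_\rho$ in $Q_r$ to any other cube of radius $r$.

\begin{remark}
For $f=\chi=0$, the least $f'\geq0$ satisfying~\eqref{eq:transfer-hyp} is the odometer in $V$ of the divisible sandpile with masses $\eta'$ and capacities $\eta$. So, up to the error $t$, that odometer bounds in law the extra activity caused by replacing $\eta$ with $\eta'$.
\end{remark}

\section{Finite-size criterion for fixation}\label{sec:criterion}

\begin{proposition}[Finite-size criterion]\label{prop:criterion}
There are $\theta_*>0$ and $L_*<\infty$, depending only on $d$, such that the following holds. If $\rho\in\R$, $L\geq L_*$, $H\geq L^\alpha$ and
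\[
\P\bigl(\|u^0_{Q_L}(\eta_\rho)\|>H\bigr)\leq\theta_*\,,
\]
then $\rho_c\geq\rho-16H/L^2$.
\end{proposition}

\begin{proof}
Write $\theta(\rho,L,H)$ for the probability in the statement. It is the probability that $\eta_\rho$ has no supersolution in $Q_L$ bounded by $H$. In every transfer below, the tolerance is comparable to the current value of $H$ and the functions are $O(H)$. So the size conditions of Proposition~\ref{prop:transfer} hold when $L_*$ is large.

\emph{Step 1: A second attempt.} Transfer from $(\eta_\rho,0)$ to $(\eta_\rho,H+1)$ with tolerance $H/2$. An $\cI$-supersolution bounded by $H$ gives an $\cI'$-supersolution bounded by $3H$. Whether there is an $\cI'$-supersolution bounded by $H$ depends only on entries of index at most $H$, so by property~(b) this event is independent of $\cI$. Therefore
\[
\theta(\rho,L,3H)\leq\theta(\rho,L,H)^2+\err(H/2)\,.
\]

\emph{Step 2: Gluing.} Put $\tilde\rho\coloneqq\rho-8H/L^2$. For each of the at most $C_1=C_1(d)$ points $z\in\lfloor L/2\rfloor\Z^d\cap Q_{5L}$, let $f_z(x)\coloneqq8H|x-z|^2/L^2$, so that $\tilde\rho+\Delta f_z=\rho$. Transfer from $(\eta_\rho,0)$ to $(\eta_{\tilde\rho},f_z)$ with tolerance $H$. Except with probability $\theta(\rho,L,3H)+\err(H)$, there is a supersolution $m_z$ for $\eta_{\tilde\rho}$ in $z+Q_L$ with $f_z\leq m_z\leq f_z+4H$. Suppose that all the $m_z$ exist, and define
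\[
m(x)\coloneqq\min\{m_z(x):x\in z+Q_L\},\qquad x\in\bar Q_{4L}\,.
\]
Each $x$ has a point $z$ with $|x-z|^2\leq3L^2/16$, so $m\leq6H$. On $\partial(z+Q_L)$ we have $m_z\geq8H$. Thus, if $z$ attains the minimum at $x\in Q_{4L}$, then $m\leq m_z$ at every neighbor of $x$. By~\eqref{eq:monotone}, $m$ is a supersolution in $Q_{4L}$. Hence
\begin{equation}\label{eq:recursion}
\theta\bigl(\rho-8H/L^2,\,4L,\,8H\bigr)\leq C_1\bigl(\theta(\rho,L,H)^2+2\err(H/2)\bigr)\,.
\end{equation}
Set $L_n\coloneqq4^nL$ and $H_n\coloneqq8^nH$. Then $H_n\geq L_n^\alpha$ because $\alpha\leq3/2$. Set also
\[
\rho_n\coloneqq\rho-8\sum_{j<n}H_j/L_j^2\geq\rho-16H/L^2\,.
\]
Take $\theta_*\coloneqq1/(4C_1)$, and take $L_*$ so large that $2C_1\err(H_n/2)\leq2^{-n-2}\theta_*$ for all $n$. Induction in~\eqref{eq:recursion} gives $\theta(\rho_n,L_n,H_n)\leq2^{-n}\theta_*$.

\emph{Step 3: Fixation.} We may assume $\rho-16H/L^2>0$. Let $\eta\colon\Z^d\to\N_0$ be periodic with mean $\rho'<\rho-16H/L^2$. Then $\eta-\rho'$ is the Laplacian of a periodic, hence bounded, function. Put $\kappa_n\coloneqq32H_n/L_n^2$, so that $\kappa_{n+1}=\kappa_n/2$. For large $n$ we have $\rho'+\kappa_n\leq\rho_n$, so we may transfer from $(\eta_{\rho_n},0)$ to $(\eta,\kappa_n|x|^2)$ with tolerance $H_n$. By the Borel--Cantelli lemma, almost surely there is $n_0$ such that, for every $n\geq n_0$, the configuration $\eta$ has a supersolution $m_n$ in $Q_{L_n}$ with
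\[
\kappa_n|x|^2\leq m_n(x)\leq\kappa_n|x|^2+2H_n\,.
\]
For $x\in\partial Q_{L_n}$,
\[
m_{n+1}(x)\leq\tfrac12\kappa_n|x|^2+16H_n\leq\kappa_n|x|^2\leq m_n(x)\,.
\]
Applying Lemma~\ref{lem:least} successively in $Q_{L_n},Q_{L_{n-1}},\dots,Q_{L_{n_0}}$ gives $u^0_{Q_{L_n}}(\eta)(0)\leq m_{n_0}(0)$ for all $n\geq n_0$. So the limiting odometer of $\eta$ at the origin is finite, and the same holds for each translate of $\eta$. A uniformly chosen translate is ergodic, so Theorem~\ref{thm:RSZ} gives $\rho'\leq\rho_c$. Finally let $\rho'$ increase to $\rho-16H/L^2$ through the rationals.
\end{proof}

\section{Gaussian regime}\label{sec:gaussian}

From now on $\sigma$ is i.i.d., nonconstant and $\N_0$-valued, with mean $\rho$ and a finite moment of order $p>2d$. We do not assume $\rho=\rho_c$ until Section~\ref{sec:end}.

\subsection{The deviation scale}
Write $v_r^b\coloneqq u^b_{Q_r}(\eta_\rho)$. For the divisible sandpile with capacity $\rho$, the corresponding odometer would stay within a constant of $b$. We measure upward and downward deviations from this behavior by
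\[
q_r^+(t)\coloneqq\P\bigl(\max_{Q_r}v_r^0>t\bigr),\qquad q_r^-(t)\coloneqq\P\bigl(\min_{Q_r}v_r^t<2t/3\bigr),\qquad q_r\coloneqq q_r^++q_r^-\,.
\]
The \textbf{deviation scale} is
\begin{equation}\label{eq:N}
N(r)\coloneqq\max\Bigl\{r^\alpha,\ \sup_{t>0}\,t\,q_r(t)^{1/40}\Bigr\}\,.
\end{equation}
The exponent $40$ is chosen large enough for the union bounds in Section~\ref{sec:rough}.

\begin{lemma}\label{lem:apriori}
For all $r\geq1$, we have $N(r)\leq Cr^2$.
\end{lemma}

\begin{proof}
Let $t\geq C'r^2$ with $C'$ large, let $b\in\{0,t\}$, and let $(w_n)$ be the exploration that constructs $v_r^b$ in Lemma~\ref{lem:least}. Then
\[
w_n-\lceil b\rceil=G_{Q_r}Z(w_n)-G_{Q_r}\cL w_n\,.
\]
Since $\eta_\rho$ is bounded, \eqref{eq:height-lower} gives $\cL w_n\geq-C$, and the final function satisfies $\cL v_r^b\leq C$. On the event of Lemma~\ref{lem:noise}, induction and~\eqref{eq:exit} give $w_n\leq\lceil b\rceil+t/5$ for all $n$, and then $v_r^b\geq\lceil b\rceil-t/5$. So $q_r(t)\leq\err(t)$ for $t\geq C'r^2$. For smaller $t$ use $q_r\leq2$.
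\end{proof}

The next lemma shows that $N(r)$ controls the comparison with arbitrary deterministic boundary data. Given a cube $B$ and a configuration $\eta$, we say that $B$ \textbf{passes the test} $(f,t)$ if both of the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Every supersolution $m$ for $\eta$ in $B$ with $m\geq f$ on $\partial B$ satisfies $m\geq f-t$ on $B$.
\item\label{T2} If $f\geq0$ on $\bar B$, then $\eta$ has a supersolution $m$ in $B$ with $f\leq m\leq f+t$ on $\bar B$.
\end{enumerate}
This event depends only on the instructions at sites of $\bar B$.

\begin{lemma}[Tests]\label{lem:test}
Let $B$ be a cube of radius $r$ and let $t>0$. Let $\eta\colon B\to\Z$ and $f\colon\bar B\to\R$ be deterministic, with $\|f\|\leq t^{21/20}$ and $\eta+\Delta f=\rho+\Delta\chi$ on $B$ for some $\chi$ with $\|\chi\|\leq6$. Then $B$ fails the test $(f,t)$ with probability at most $C(N(r)/t)^{40}$.
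\end{lemma}

\begin{proof}
We may assume that $t/N(r)$ exceeds a large constant. Then $t/10$ is admissible and large, and the size conditions in the transfers below hold. A transfer from $(\eta_\rho,0)$ to $(\eta,f)$ with tolerance $t/2$ shows that \ref{T2} fails with probability at most $q_r^+(t/2)+\err(t/2)$.

Suppose that $m$ violates~\ref{T1}. Then $s<\max_{\bar B}(f-m)\leq2s$ for some $s\in\{t,2t,4t,\dots\}$, and so $m\geq(f-2s)^+$. For fixed $s$, transfer from $(\eta,(f-2s)^+)$ to $(\eta_\rho,(2s-f)^+)$ with tolerance $s/10$, where $\eta_\rho$ is translated to the center of $B$. Hypothesis~\eqref{eq:transfer-hyp} holds because the two functions differ by $f-2s$. The resulting supersolution is within $s/10$ of $m-f+2s$. It is therefore at least $1.9s$ on $\partial B$, and less than $1.1s$ somewhere in $B$. Such a supersolution exists with probability at most $q_r^-(1.9s)$. So \ref{T1} fails with probability at most $\sum_s\bigl(q_r^-(1.9s)+\err(s/10)\bigr)$. The lemma follows from $q_r(s)\leq(N(r)/s)^{40}$ and $\err(s)\leq Cs^{-40}$.
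\end{proof}

Except in Proposition~\ref{prop:gaussian}, tests are applied to $\eta=\eta_\rho$ and a function $h$ harmonic in $B$. If $B\subseteq Q_L$ passes the test $(h,t)$ and $v=v_L^b$, then
\begin{equation}\label{eq:use-test}
v\geq h\text{ on }\partial B\ \Longrightarrow\ v\geq h-t\text{ on }B,\qquad v\leq h\text{ on }\partial B\ \Longrightarrow\ v\leq h+t\text{ on }B\,.
\end{equation}
For the second implication, note that $h\geq0$ by the maximum principle, and use \ref{T2} with Lemma~\ref{lem:least}. Testing $Q_r$ with the constant function $b$ gives
\begin{equation}\label{eq:sup-tail}
\P\bigl(\|v_r^b-b\|>t\bigr)\leq C\bigl(N(r)/t\bigr)^{40}\qquad\text{whenever }0\leq b\leq t^{21/20}\,.
\end{equation}

\subsection{Explosion via variance growth}
Let $Y_r\coloneqq G_{Q_r}(\sigma-\rho)$, so that $\sigma+\Delta Y_r=\rho$ on $Q_r$.

\begin{lemma}[Potential of the initial configuration]\label{lem:potential}
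We have $\E\|Y_r\|\leq Cr^\alpha$. Moreover, $\liminf_{r}\P(Y_r(0)>Ar^\alpha)>0$ for every $A<\infty$.
\end{lemma}

\begin{proof}
The orthonormal Dirichlet eigenfunctions of $-\Delta$ in $Q_r$ are products of sines, indexed by $k\in\{1,\dots,2r+1\}^d$. The $k$-th one is bounded by $Cr^{-d/2}$, has Lipschitz constant at most $Cr^{-d/2}|k|/r$, and has eigenvalue at least $c|k|^2/r^2$. Since $d\leq3$, Parseval's identity gives $\sum_yG_{Q_r}(x,y)^2\leq Cr^{2\alpha}$ and
\[
\sum_y\bigl(G_{Q_r}(x,y)-G_{Q_r}(x',y)\bigr)^2\leq Cr^{2\alpha}\sum_k|k|^{-4}\min\Bigl(1,\frac{|k|\,|x-x'|}{r}\Bigr)^2\leq Cr^{2\alpha}\frac{|x-x'|}{r}\,.
\]
By the Marcinkiewicz--Zygmund and Minkowski inequalities, the $L^p$ norms of $Y_r(x)$ and $Y_r(x)-Y_r(x')$ are at most $Cr^\alpha$ and $Cr^\alpha(|x-x'|/r)^{1/2}$. Dyadic chaining gives $\E\|Y_r\|\leq Cr^\alpha\sum_{j\geq0}2^{jd/p-j/2}$, and the series converges because $p>2d$.

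By~\eqref{eq:exit} and Cauchy--Schwarz, $\var(Y_r(0))\geq\var(\sigma(0))\,r^4/|Q_r|\geq cr^{2\alpha}$. Also $\max_yG_{Q_r}(0,y)=o(r^\alpha)$. The second claim follows from the Lindeberg central limit theorem.
\end{proof}

\begin{proposition}[Gaussian regime]\label{prop:gaussian}
If $\liminf_rN(r)/r^\alpha<\infty$, then for every $A<\infty$ we have $\limsup_r\P(u_r(0)>Ar^\alpha)>0$.
\end{proposition}

\begin{proof}
Let $r\to\infty$ along a sequence on which $N(r)/r^\alpha$ is bounded. Choose $A'$ such that the bound in Lemma~\ref{lem:test} is at most $1/2$ for $t=A'r^\alpha$. By Lemma~\ref{lem:potential}, the event
\[
\bigl\{Y_r(0)>(A+A')r^\alpha,\ \|Y_r\|\leq t^{21/20}\bigr\}
\]
has probability bounded below for large $r$. Condition on a configuration $\sigma$ in this event, and apply Lemma~\ref{lem:test} with $\eta=\sigma$ and $f=Y_r$. Both $u_r$ and $Y_r$ vanish on $\partial Q_r$. So with conditional probability at least $1/2$, \ref{T1} gives $u_r(0)\geq Y_r(0)-t>Ar^\alpha$.
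\end{proof}

\section{Rough regime}\label{sec:rough}

Throughout this section we assume that $N(r)/r^\alpha\to\infty$. Our goal is the following.

\begin{proposition}[Rough regime]\label{prop:rough}
Suppose that $N(r)/r^\alpha\to\infty$ and that
\begin{equation}\label{eq:small}
\P\bigl(u_r(0)>Ar^\alpha\bigr)\to0\qquad\text{for some }A<\infty\,.
\end{equation}
Then $\rho<\rho_c$.
\end{proposition}

Call $R\in\N$ a \textbf{regular scale} if
\begin{equation}\label{eq:regular}
N(r)\leq N(R)\max\bigl\{(r/R)^\alpha,(r/R)^3\bigr\}\qquad\text{for all }r\geq1\,.
\end{equation}
There are arbitrarily large regular scales. Indeed, there are arbitrarily large $R_0$ such that $N(r)/r^\alpha\leq N(R_0)/R_0^\alpha$ for all $r\leq R_0$. By Lemma~\ref{lem:apriori}, some $R$ maximizes $N(r)/r^3$ over $r\geq R_0$. Then~\eqref{eq:regular} holds for $r\geq R_0$ by the choice of $R$, and it extends to $r<R_0$ by the choice of $R_0$.

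In the rest of the section $R$ is a regular scale, $N\coloneqq N(R)$, and limits are taken as $R\to\infty$ through regular scales. The next two lemmas do not use~\eqref{eq:small}.

\subsection{Equicontinuity at regular scales}

\begin{lemma}[Equicontinuity]\label{lem:equi}
For all $K\in\N$ and $M,\eps>0$ there is $\delta>0$ such that the following holds for all large regular $R$ and all $b\in[0,MN]$. With probability at least $1-\eps$, the function $v=v^b_{2KR}$ satisfies
\[
|v(x)-v(y)|\leq\eps N\qquad\text{for all $x,y\in Q_{KR}$ with }|x-y|_\infty\leq\delta R\,.
\]
\end{lemma}

\begin{proof}
Put $L\coloneqq2KR$, $\gamma\coloneqq1/100$ and $\ell(x)\coloneqq L-|x|_\infty$. Define the weighted H\"older seminorm
\[
\Gamma\coloneqq\max\bigl\{(\ell(x)/s)^\gamma\osc(v;x+Q_s):x\in Q_L,\ s\in\{1,2,4,\dots\},\ s\leq\ell(x)\bigr\}\,.
\]
For $x,y$ as in the statement and $\delta\leq1/2$, we have $|v(x)-v(y)|\leq(2\delta)^\gamma\Gamma$. So it suffices to find an integer $J=J(d)\geq4$ such that, for every $A\geq2M$ and all large $R$,
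\begin{equation}\label{eq:Gamma}
\P(\Gamma>32JAN)\leq C_KA^{-40}\,.
\end{equation}
By~\eqref{eq:regular}, $N(r)\leq C_KN\,(r/L)^\alpha$ for $r\leq L$. In particular~\eqref{eq:sup-tail} gives $\P(\|v\|>AN)\leq C_KA^{-40}$. Suppose now that $\|v\|\leq AN$ and $\Gamma>32JAN$. We show that one test from a deterministic list fails.

\emph{Step 1: The extremal cube.} Let $(x,s)$ attain $\Gamma$, and put $\omega\coloneqq\osc(v;x+Q_s)$. Since $\omega\leq AN$,
\[
s<\frac{\ell(x)}{32J}\qquad\text{and}\qquad\omega=\Gamma\,(s/\ell(x))^\gamma\geq AN(s/L)^\gamma\,.
\]
Choose $z\in s\Z^d$ with $|z-x|_\infty\leq s$, and let $B\coloneqq z+Q_{Js}$. Then $\bar B\subseteq x+Q_{2Js}$, so $\ell\geq\ell(x)/2$ on $\bar B$. For distinct $y,y'\in\bar B$, apply the definition of $\Gamma$ at $y$, with the least power of two that is at least $|y-y'|_\infty$. This power is at most $8Js\leq\ell(y)$, and we obtain
\begin{equation}\label{eq:holder}
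|v(y)-v(y')|\leq2\omega\bigl(|y-y'|_\infty/s\bigr)^\gamma\,.
\end{equation}

\emph{Step 2: Rounding the boundary data.} Let $t$ be the integer power of two in $(\omega/32,\omega/16]$. Partition $\partial B$, by a rule depending only on $(z,s)$, into at most $C_J$ cells of $\ell^\infty$-diameter at most $64^{-1/\gamma}s$. By~\eqref{eq:holder}, $v$ oscillates by less than $t$ on each cell. On each cell let $g$ be the minimum of $v$ there, rounded down to a multiple of $t$. Then
\[
0\leq g\leq v\leq g+2t\ \text{ on }\partial B,\qquad\osc(g;\partial B)\leq5J^\gamma\omega\leq C_Jt\,.
\]
Let $h$ be the harmonic extension of $g$ to $B$. Suppose that $B$ passes the tests $(h,t)$ and $(h+2t,t)$. Then $h-t\leq v\leq h+3t$ on $B$ by~\eqref{eq:use-test}, and~\eqref{eq:gradient} gives
\[
\omega\leq4t+\osc(h;z+Q_{2s})\leq\bigl(\tfrac14+CJ^{\gamma-1}\bigr)\omega\,.
\]
We fix $J$ so large that this is impossible. So one of the two tests fails.

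\emph{Step 3: The union bound.} For each $s$ there are at most $C(L/s)^d$ choices of $z$. The tolerance $t$ is a power of two between $AN(s/L)^\gamma/32$ and $AN$. Given $(s,z,t)$, there are at most $C(L/s)^\gamma$ choices for the value of $g$ on one cell, and then at most $C$ choices for its other values. Since $N\geq R^{1/2}$, we have $t\geq c_KAN^{49/50}$. So for large $R$ all the test functions are bounded by $3AN\leq t^{21/20}$. By Lemma~\ref{lem:test}, the probability that some test in the list fails is at most
\[
C\sum_s(L/s)^{d+\gamma}\sum_t\Bigl(\frac{N(Js)}{t}\Bigr)^{40}\leq C_KA^{-40}\sum_s(s/L)^{40(\alpha-\gamma)-d-\gamma}\leq C_KA^{-40}\,,
\]
where $s$ runs over the powers of two below $L/J$. This proves~\eqref{eq:Gamma}.
\end{proof}

\subsection{Deviations occur with positive probability}
The supremum in~\eqref{eq:N} might come from very large and very rare deviations. At a regular scale it does not. The reason is that such a deviation requires either two separate failures at a smaller scale, or one failure that is too large for its scale.

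\begin{lemma}[Typical deviations]\label{lem:typical}
There are $M<\infty$ and $c_*>0$ such that, for every large regular $R$, some $t\in[N/2,MN]$ satisfies $q_R(t)\geq c_*$.
\end{lemma}

\begin{proof}
We show that there is $M$ such that, for all large regular $R$, all $t\geq MN$ and $b\in\{0,\lceil t\rceil\}$,
\begin{equation}\label{eq:improved}
\P\bigl(\|v_R^b-b\|>t/4\bigr)\leq\tfrac12\bigl(N/(2t)\bigr)^{40}\,.
\end{equation}
This gives $tq_R(t)^{1/40}\leq N/2$ for $t\geq MN$. Since $N>R^\alpha$ for large $R$, some $t<MN$ then has $tq_R(t)^{1/40}\geq0.9N$. For this $t$ we have $q_R(t)\geq(0.9/M)^{40}$, and $t\geq N/2$ because $q_R\leq2$.

Write $v\coloneqq v_R^b$. Let $K\geq5$ be a large constant, and put $r\coloneqq\lfloor R/K\rfloor$ and $k\coloneqq K^{\alpha-1/4}$.

\emph{Step 1: Barriers.} Let $\cC$ be the family of cubes of radius $r$ whose centers have all their coordinates in
\[
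\{\pm(R-r)\}\cup\bigl(\lfloor r/2\rfloor\Z\cap[-(R-r),R-r]\bigr)\,.
\]
These cubes lie in $Q_R$, and there are at most $CK^d$ of them. By choosing the nearest center in each coordinate, we find for each $x\in Q_R$ a cube $B_x\in\cC$ that contains $x$ and satisfies
\begin{equation}\label{eq:cover}
|y-x|\geq r/2\qquad\text{for all }y\in\partial B_x\cap Q_R\,.
\end{equation}
For $B_0\in\cC$, let $B_0^*$ be the union of the cubes $B\in\cC$ with $\bar B\cap\bar B_0\neq\varnothing$. It lies in a cube of radius $5r$. Define
\[
\Phi_{B_0}\coloneqq c_1t\,G_{Q_R}\Bigl(\frac1{R^2}+\frac{\one_{B_0^*}}{r^2k}\Bigr)\,.
\]
By~\eqref{eq:exit} and~\eqref{eq:green-cube}, we can fix $c_1\in(0,1]$, independent of $K$, such that $0\leq\Phi_{B_0}\leq t/8$. We use a coarse and a fine tolerance,
\[
t_1\coloneqq\frac{c_1t}{48k}\ \geq\ t_2\coloneqq\frac{c_1t}{48K^2}\,.
\]
The test functions for $B\in\cC$ are $b\pm h$, where $h$ is the harmonic extension from $\partial B$ of $\Phi_{B_0}+a\one_{Q_R}$, for some $B_0\in\cC$ and some $a\in t_2\Z\cap[t/8,Kt]$. In total there are at most $CK^{2d+3}\leq CK^9$ of them. For large $R$ and all $t\geq N$, they are bounded by $(K+3)t\leq t_2^{21/20}$.

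\emph{Step 2: Three good events.} Consider the following events.
\begin{enumerate}[label=(E\arabic*)]
\item $\|v-b\|\leq Kt/2$.
\item Every cube of $\cC$ passes all its tests with tolerance $t_1$.
\item There are no $B,B'\in\cC$ with $\bar B\cap\bar B'=\varnothing$ that both fail a test with tolerance $t_2$.
\end{enumerate}
Regularity gives $N(r)\leq K^{-\alpha}N$. By~\eqref{eq:sup-tail}, Lemma~\ref{lem:test} and independence, the three failure probabilities are at most
\[
CK^{-40}(N/t)^{40},\qquad CK^9\bigl(K^{-1/4}N/t\bigr)^{40}=CK^{-1}(N/t)^{40},\qquad C_K(N/t)^{80}\,.
\]
Choose first $K$ and then $M$ large. For $t\geq MN$, the sum is then at most the right side of~\eqref{eq:improved}.

\emph{Step 3: Touching.} Suppose that the three events hold but $\max_{Q_R}\iota(v-b)>t/4$ for a sign $\iota\in\{\pm1\}$. By (E3) there is $B_0\in\cC$ such that $B_0^*$ contains every cube that fails a test with tolerance $t_2$. Write $\Phi\coloneqq\Phi_{B_0}$, and let $x\in Q_R$ attain
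\[
a^*\coloneqq\max_{Q_R}\bigl(\iota(v-b)-\Phi\bigr)\in(t/8,Kt/2]\,.
\]
Take $a\in t_2\Z\cap[a^*,a^*+t_2)$. Since $v=b$ on $\partial Q_R$, we have $\iota(v-b)\leq\Phi+a\one_{Q_R}$ on $\bar Q_R$. Let $B\coloneqq B_x$, and let $h$ be the harmonic extension of $\Phi+a\one_{Q_R}$ from $\partial B$. Put $t'\coloneqq t_1$ if $B\subseteq B_0^*$, and $t'\coloneqq t_2$ otherwise. In both cases $B$ passes its tests with tolerance $t'$, so~\eqref{eq:use-test} gives
\begin{equation}\label{eq:touch}
\Phi(x)+a^*=\iota(v(x)-b)\leq h(x)+t'\,.
\end{equation}
In both cases we also have $-\Delta\Phi\geq12t'/r^2$ on $B$, and $a\geq3t'$. By~\eqref{eq:exit} and~\eqref{eq:cover}, $G_B\one(x)\geq\frac{r^2}4\P_x(X_{\tau_B}\in Q_R)$. Therefore
\[
\Phi(x)+a-h(x)=G_B(-\Delta\Phi)(x)+a\,\P_x(X_{\tau_B}\notin Q_R)\geq3t'\,.
\]
Since $a<a^*+t'$, this contradicts~\eqref{eq:touch}, and~\eqref{eq:improved} follows.
\end{proof}

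\subsection{Upward deviations are negligible}
From here to the end of the section we assume~\eqref{eq:small}.

\begin{lemma}[No upward deviations]\label{lem:up}
Fix $K\in\N$ and $\eps>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $q^+_{KR}(\eps N)\to0$.
\item Let $V\subseteq Q_{KR}$, $\rho'\in\R$ and $f\colon\bar V\to[0,KN]$ be deterministic, with $\rho'+\Delta f\leq\rho$ on $V$. With probability $1-o(1)$, uniformly in these data, $\eta_{\rho'}$ has a supersolution $m$ in $V$ with $f\leq m\leq f+\eps N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\coloneqq2KR$. For $x\in Q_L$ we have $Q_L\subseteq x+Q_{2L}$, so $u_L(x)$ is stochastically dominated by $u_{2L}(0)$. Since $R^\alpha=o(N)$, assumption~\eqref{eq:small} shows that $u_L(x)/N\to0$ in probability, uniformly in $x$.

On $Q_L$ we have $\eta_\rho=\sigma+\Delta(Y_L-\chi_\rho)$. By Lemma~\ref{lem:potential}, $\|Y_L-\chi_\rho\|\leq\eps N/10$ with probability $1-o(1)$. For every $\sigma$ in this event, a transfer from $(\sigma,0)$ to $(\eta_\rho,0)$ with tolerance $\eps N$ gives
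\[
\P\bigl(v_L^0(x)>2\eps N\bigr)\leq\P\bigl(u_L(x)>\eps N\mid\sigma\bigr)+\err(\eps N)\,.
\]
Average over these $\sigma$. As $\eps$ is arbitrary, $v_L^0(x)/N\to0$ in probability, uniformly in $x$. For each $\delta>0$, the cube $Q_{KR}$ has a $\delta R$-net of bounded size. Hence Lemma~\ref{lem:equi} gives $\max_{Q_{KR}}v_L^0/N\to0$ in probability. Since $v^0_{KR}\leq v_L^0$, this proves~(a).

For~(b), restrict $v^0_{KR}$ to $\bar V$ and transfer from $(\eta_\rho,0)$ to $(\eta_{\rho'},f)$ with tolerance $\eps N/2$. The failure probability is at most $q^+_{KR}(\eps N/2)+\err(\eps N/2)$.
\end{proof}

\subsection{Fixation at a higher density}
For each large regular $R$, fix $t\in[N/2,MN]$ as in Lemma~\ref{lem:typical}. The deviation found there must now be downward, and by equicontinuity it occupies a macroscopic cube.

\begin{lemma}[Macroscopic dips]\label{lem:dip}
There are $\delta,c_2>0$ such that, for every large regular $R$, some deterministic cube $D\subseteq Q_{2R}$ of radius $\lfloor\delta R\rfloor$ satisfies
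\[
\P\bigl(v_{4R}^{0.9t}\leq0.7t\text{ on }D\bigr)\geq2c_2\,.
\]
\end{lemma}

\begin{proof}
Write $v\coloneqq v_{4R}^{0.9t}$. By Lemma~\ref{lem:up}(a), $q_R^+(t)\to0$, so $q_R^-(t)\geq c_*/2$ for large $R$. By Lemma~\ref{lem:up}(b) with $f\equiv0.9t$, we have $v\leq t$ with probability $1-o(1)$. In that case $v\leq v_R^t$ on $Q_R$ by Lemma~\ref{lem:least}. Hence $\min_{Q_R}v<2t/3$ with probability at least $c_*/3$.

By Lemma~\ref{lem:equi}, there is $\delta\in(0,1/4)$ such that, with probability at least $1-c_*/6$, the function $v$ oscillates by at most $t/30$ on every cube of radius $\lfloor\delta R\rfloor$ in $Q_{2R}$. Cover $Q_R$ by at most $C_\delta$ such cubes. With probability at least $c_*/6$, we have $v\leq0.7t$ on one of them. The pigeonhole principle gives $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rough}]
Let $K$ be a large integer, to be chosen in terms of $M$, $\delta$ and $c_2$, and then let $R$ be a large regular scale. Put
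\[
L\coloneqq KR,\qquad\rho'\coloneqq\rho+40t/L^2,\qquad w\coloneqq u^0_{Q_L}(\eta_{\rho'})\,.
\]
We will prove that
\begin{equation}\label{eq:goal}
\P(\|w\|>2t)\leq\theta_*\,.
\end{equation}
For large $R$ we have $2t\geq N\geq L^\alpha$. So Proposition~\ref{prop:criterion} then gives $\rho_c\geq\rho'-32t/L^2>\rho$, as required.

Lemma~\ref{lem:up}(b) with $f=(\rho'-\rho)G_{Q_L}\one\leq480t$ shows that $\|w\|\leq500t$ with probability $1-o(1)$. We lower this bound to $2t$ in steps of $t/20$, of which there are fewer than $10^4$. It therefore suffices to show that, for each deterministic $a\in[2t,500t]$,
\begin{equation}\label{eq:descent}
\P\bigl(a-t/20<\|w\|\leq a\bigr)\leq10^{-5}\theta_*\,.
\end{equation}

\emph{Step 1: Pins.} Let $\mathcal Z$ be the set of $z\in10R\Z^d$ with $z+Q_{4R}\subseteq Q_L$. Call $z\in\mathcal Z$ a \textbf{pin} if $\eta_{\rho'}$ has a supersolution in $z+Q_{4R}$ that is at least $a$ on $\partial(z+Q_{4R})$ and at most $a-t/10$ on $z+D$. These events are independent for different $z$. By Lemma~\ref{lem:least},
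\begin{equation}\label{eq:pin}
\|w\|\leq a\quad\Longrightarrow\quad w\leq a-t/10\ \text{ on $z+D$ for every pin }z\,.
\end{equation}
To bound the probability of a pin, transfer with tolerance $0.02t$ from $(\eta_\rho,0)$ to $(\eta_{\rho'},f')$, where
\[
f'\coloneqq a-0.88t+(\rho'-\rho)G_{z+Q_{4R}}\one\,.
\]
By~\eqref{eq:exit}, the last term is at most $0.06t$ when $K\geq400$. On the event of Lemma~\ref{lem:dip}, the supersolution obtained from $v_{4R}^{0.9t}$ is at least $0.9t+a-0.88t-0.02t=a$ on the boundary. On $z+D$ it is at most $0.7t+a-0.88t+0.06t+0.02t=a-t/10$. So for large $R$, each $z\in\mathcal Z$ is a pin with probability at least $c_2$.

\emph{Step 2: Pins are hit quickly.} Call $S\subseteq\mathcal Z$ \textbf{dense} if every point of $Q_L$ is within distance $K^{1/5}R$ of $S$. The set of pins fails to be dense with probability at most $CK^d(1-c_2)^{cK^{d/5}}$, which is less than $10^{-6}\theta_*$ for large $K$.

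For a dense set $S$, let $V_S\coloneqq Q_L\setminus\bigcup_{z\in S}(z+D)$. By the local central limit theorem, for large $R$ a walk started anywhere in $Q_L$ lies in $\bigcup_{z\in S}(z+D)$ at time $\lfloor K^{2/5}R^2\rfloor$ with probability at least $c\delta^dK^{-d/5}$. The Markov property and $d\leq3$ give
\[
\|G_{V_S}\one\|\leq C\delta^{-d}K^{(d+2)/5}R^2\leq C\delta^{-d}L^2/K\,.
\]
We take $K$ so large that $(\rho'-\rho)\|G_{V_S}\one\|\leq t/40$ for every dense $S$.

\emph{Step 3: Descent.} For each dense $S$, apply Lemma~\ref{lem:up}(b) in $V_S$, with $\eps=1/80$ and
\[
f=a-t/10+(\rho'-\rho)G_{V_S}\one\,.
\]
The number of sets $S$ is bounded in terms of $K$. So with probability $1-o(1)$, for every dense $S$ there is a supersolution $m_S$ for $\eta_{\rho'}$ in $V_S$ with
\[
a-t/10\leq m_S\leq a-t/20\,.
\]
Suppose that this holds, that the set $S$ of pins is dense, and that $\|w\|\leq a$. Each point of $\partial V_S$ lies either in $\partial Q_L$, where $w=0$, or in some $z+D$ with $z\in S$, where~\eqref{eq:pin} applies. Thus $w\leq m_S$ on $\partial V_S$, and hence on $V_S$ by Lemma~\ref{lem:least}. Together with~\eqref{eq:pin}, this gives $\|w\|\leq a-t/20$. This proves~\eqref{eq:descent} for large $R$, and with it~\eqref{eq:goal}.
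\end{proof}

\section{Explosion at the critical density}\label{sec:end}

\begin{lemma}[Zero--one law]\label{lem:01}
The variable $\Lambda\coloneqq\limsup_rr^{-\alpha}u_r(0)\in[0,\infty]$ is almost surely constant.
\end{lemma}

\begin{proof}
Let $\Lambda(x)\coloneqq\limsup_rr^{-\alpha}u_r(x)$. By monotonicity in the domain, $\Lambda(x)$ is unchanged if the cubes are centered at $x$. So by ergodicity it suffices to show that $\Lambda(x)=\Lambda(0)$ almost surely.

If $u_\infty$ is finite everywhere, both sides vanish. Suppose that $u_r(y)\to\infty$ for some $y$. On $Q_r$ we have $0\leq\sigma+\cL u_r\leq1$. By the strong law of large numbers for the arrows at $y$, each $z\sim y$ satisfies $u_r(z)\geq(\frac1{2d}-o(1))u_r(y)$. Hence $u_r\to\infty$ at every site, and the ratios $u_r/u_r(0)$ are bounded at each site. Divide $0\leq\sigma+\cL u_r\leq1$ by $u_r(0)$ and use the strong law again. It follows that every subsequential limit of $u_r/u_r(0)$ is a nonnegative harmonic function on $\Z^d$, and is therefore constant. Thus $u_r(x)/u_r(0)\to1$.
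\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:growth}]
Let $\rho=\rho_c$. If $\liminf_rN(r)/r^\alpha<\infty$, then Theorem~\ref{thm:growth}(i) is Proposition~\ref{prop:gaussian}. Otherwise Proposition~\ref{prop:rough} shows that~\eqref{eq:small} is false, which is again Theorem~\ref{thm:growth}(i). Consequently $\P(\Lambda\geq A)>0$ for every $A$, and Lemma~\ref{lem:01} gives $\Lambda=\infty$ almost surely. This is Theorem~\ref{thm:growth}(ii). In particular $u_\infty(0)=\infty$ almost surely, and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:RSZ}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:below}]
For fixed $r$ and $A$, the probability $\P_\rho(u_r(0)>A)$ is continuous in $\rho$. Hence
\[
\liminf_{\rho\uparrow\rho_c}\P_\rho\bigl(u_\infty(0)>A\bigr)\geq\P_{\rho_c}\bigl(u_r(0)>A\bigr)\,,
\]
and the right side tends to $1$ as $r\to\infty$.

The second claim uses a change of measure in the spirit of \citet{CCFS}. Let $\rho\coloneqq\rho_c-r^{-d/2}$ with $r$ large. For the configuration in $Q_r$, the density of $\P_{\rho_c}$ with respect to $\P_\rho$ has second moment $\exp(|Q_r|(\rho_c-\rho)^2/\rho)\leq C$. By Cauchy--Schwarz,
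\[
\E_\rho[u_\infty(0)]\geq r^\alpha\,\P_\rho\bigl(u_r(0)>r^\alpha\bigr)\geq c\,r^\alpha\,\P_{\rho_c}\bigl(u_r(0)>r^\alpha\bigr)^2\,.
\]
Since $r^\alpha=(\rho_c-\rho)^{-(4-d)/d}$, the claim follows from Theorem~\ref{thm:growth}(i).
\end{proof}

\section{Open questions}\label{sec:open}

\subsubsection*{Dimensions four and higher}
Does activated random walk explode at $\rho_c$ when $d\geq4$? Our dichotomy needs the potential of the initial configuration to grow polynomially, since this is what produces regular scales. In dimension four the growth is logarithmic. For $d\geq5$ the potential is tight, and the critical divisible sandpile explodes because of rare regions of low mass \citep{BPS}. Both effects are smaller than the error in Proposition~\ref{prop:transfer}.

\subsubsection*{The size of the deviations}
We expect that the Gaussian regime is the one that holds at $\rho_c$, and that $u_r(0)$ has order $r^{(4-d)/2}$ at every large scale. The proof gives neither statement, and it does not show that the exponent in Corollary~\ref{cor:below} is sharp.

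\subsubsection*{Other initial configurations and other models}
The moment condition is used only to bound $\|Y_r\|$ in Lemma~\ref{lem:potential}. Does every ergodic configuration of density $\rho_c$ explode when $\lambda<\infty$? One may also ask about the stochastic sandpile, in which particles leave a site in pairs. There the coupling in Proposition~\ref{prop:transfer} would have to respect the parity of the odometer.

\end{document}
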